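\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\OS}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Bardos--Tartar Conjecture in a Channel with No-Slip Walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bardos and Tartar conjectured that the solution operator of the Navier--Stokes equations has dense range. We prove this for unforced flow in a periodic channel with no-slip walls, in every dimension $d\geq2$. In fact the values of smooth solutions that exist for all negative times are dense. These solutions emanate from a decaying Kolmogorov flow of high wavenumber. Away from the walls the linearisation about this flow splits into classes, each of which reduces to a two-dimensional one. We identify the most unstable class at a fixed streamwise wavenumber, and show that its wave packets extend backwards in time between the walls, although the Reynolds number is unbounded. When the instability has saturated and decayed, its Reynolds stress leaves behind a large-scale flow. We show that this flow can be prescribed.
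\end{abstract}

\maketitle

\section{Introduction}

The Navier--Stokes equations are ill-posed backwards in time, and it is hard to tell which velocity fields have a past. Bardos and Tartar \cite{BT} conjectured in 1973 that such fields are nevertheless abundant: the solution operator over any fixed time should have dense range in the energy space. In this paper we prove the conjecture for unforced flow in the channel $\Omega=\T^{d-1}\times(0,2\pi)$ with no-slip walls, for every $d\geq 2$. We show that any divergence-free field of finite energy that is tangent to the walls is a limit of values $u(0)$ of smooth solutions defined for all $t\leq0$ (Theorem~\ref{thm:main}). These solutions are built on the decaying Kolmogorov flows
\begin{equation}\label{eq:kolm}
 U_N=Ne^{-N^2t}\sin(Ny)\,\eb_1,\qquad N\in\mathbb N ,
\end{equation}
where $y$ is the coordinate across the channel.

For the two-dimensional periodic problem, Constantin, Foias, Kukavica and Majda \cite{CFKM} proved that solutions with an infinite past are dense in the weaker norm $H^{-1}$; see \cite{Vuk} for filtered equations. Recently Barnes, Liew and Titi \cite{BLT} obtained density in $L^2$, which settles the conjecture in that setting. The construction in \cite{CFKM} rests on the enstrophy identity. This identity is lost at a no-slip wall, where vorticity is created, and we know of no earlier density result with this boundary condition, even for $d=2$.

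Our starting point is the analysis of Kolmogorov flows by Dullin and Worthington \cite{DW}. They decompose the linearised three-dimensional Euler equations into classes of Fourier modes, and show that each class is triangular, with a two-dimensional class in one block and pure transport in the other. We use this structure to produce unstable wave packets with an arbitrary envelope in all $d$ variables. The main difficulty is that the walls couple the classes. Going backwards in time a packet reaches the walls, and the Reynolds number tends to infinity, while the gaps between the growth rates close as $N\to\infty$. This is resolved in Section~\ref{sec:walls}. The nonlinear argument borrows two further ideas. One is the comparison of a growth rate with the energy bound, as in Grenier \cite{Gre}. The other is that decaying oscillations deposit their Reynolds stress in the large scales, as in Bourgain and Pavlovi\'c \cite{BP}, Coiculescu and Palasek \cite{CP}, and Palasek \cite{Pal}.

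A simple example shows that the result is not a general property of parabolic equations with an energy-conserving nonlinearity. For the viscous Burgers equation on $(0,1)$ with zero boundary values, comparison with $x/t$ and $(x-1)/t$ gives $|u|\leq 1/t$ for all data, so the range is bounded. By contrast, \eqref{eq:kolm} can store energy at a small scale for an arbitrarily long time, and its instability can release that energy in a chosen pattern.

\section{The Navier--Stokes Equations and Shear Flows}

We first fix the class of solutions. We then linearise about \eqref{eq:kolm}, reduce to two dimensions, and decompose into classes.

\subsection{Strong and Ancient Solutions}

Write $x=(x',y)\in\Omega$, so that $\eb_d$ is normal to the walls. The rectangular torus $\T^{d-1}$ has arbitrary side lengths, and $\mathcal L$ is its lattice of wave vectors. The width and the viscosity have been normalised by scaling. The equations are
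\begin{equation}\label{eq:NS}
 \partial_tu+\dv(u\otimes u)+\nabla\pi=\Delta u,\qquad \dv u=0,\qquad u|_{\partial\Omega}=0,
\end{equation}
with periodic pressure. Let $\mathcal V$ be the divergence-free fields in $C_c^\infty(\Omega)$, let $H$ be their closure in $L^2$, and let $P$ be the orthogonal projection onto $H$. The $L^2$ product is $(\cdot,\cdot)$.

A \emph{strong solution} on $[0,t_1]$ is a weak solution in
\[
 \mathcal X=L^\infty(0,t_1;H)\cap L^2(0,t_1;H^1_0)\cap L^4(0,t_1;L^\infty).
\]
We use two standard facts from the $L^p$ theory, see, e.g., \cite{Giga,Sohr}.
\begin{itemize}
\item[(F1)] Strong solutions are unique, and smooth on $(0,t_1]\times\overline\Omega$. For $t_0>0$, every derivative on $[t_0,t_1]$ is bounded in terms of $t_0$, $t_1$ and the norm in $L^\infty L^2\cap L^4L^\infty$. A solution continues as long as this norm is finite.
\item[(F2)] For $2d<p<\infty$, data in $H\cap L^p$ have strong solutions for a short time. The data whose solution exists on $[0,t_1]$ form an open set, on which the solution map into $C([0,t_1];L^p)\cap L^4L^\infty$ is smooth.
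\end{itemize}

\begin{definition}[Attainable Fields]
An \emph{ancient solution} is a smooth solution of \eqref{eq:NS} on $(-\infty,0]\times\overline\Omega$. Let $\G$ be the set of values $u(0)$ of ancient solutions, and $\overline\G$ its closure in $C^\infty(\overline\Omega)$. A field $w\in H$ is \emph{attainable} if it is the initial value of a strong solution that lies in $\overline\G$ for all small $t>0$.
\end{definition}

By (F1) and (F2), a strong solution that lies in $\overline\G$ at one time stays there as long as it exists. Our goal is to show that every $w\in\mathcal V$ is attainable.

\subsection{Linearisation and Reduction to Two Dimensions}

The flow \eqref{eq:kolm} solves \eqref{eq:NS}. Introduce the variables
\begin{equation}\label{eq:scaling}
 X=(X',Y)=Nx,\qquad \tau=N^2t,\qquad a=e^{-\tau},\qquad s=-a,\qquad \nu=1/|s| .
\end{equation}
The walls are at $Y=0$ and $Y=\ell:=2\pi N$, and $t\leq0$ corresponds to $s\leq-1$. The linearised equations are
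\begin{equation}\label{eq:lin}
 \partial_su+\sin Y\,\partial_{X_1}u+u_d\cos Y\,\eb_1+\nabla_X\pi=\nu\Delta_Xu,\qquad \dv_Xu=0 .
\end{equation}
Fix $\xi\in\R^{d-1}\setminus\{0\}$, put $\alpha=\xi_1$ and $\kappa=|\xi|$, and write
\begin{equation}\label{eq:split}
 u=e^{i\xi\cdot X'}w(s,Y),\qquad w=v\,\eb_d+i\kappa^{-2}v_Y\,\xi+w^\perp ,
\end{equation}
with $w^\perp$ orthogonal to $\xi$ and $\eb_d$. Define
\[
 \omega=(\kappa^2-\partial_Y^2)v,\qquad \mathcal B=\partial_s+i\alpha\sin Y-\nu(\partial_Y^2-\kappa^2).
\]
Eliminating the pressure shows that \eqref{eq:lin} is equivalent to
\begin{align}
 \OS v&:=\mathcal B\omega-i\alpha\sin Y\,v=0, \label{eq:OS}\\
 \mathcal Bw^\perp&=-v\cos Y\,(\eb_1-\alpha\kappa^{-2}\xi). \label{eq:Sq}
\end{align}
No slip means $v=v_Y=0$ and $w^\perp=0$ at the walls. This is the viscous form of the triangular structure in \cite{DW}, which goes back to Squire \cite{Squire}. We shall only need $\xi$ close to $\alpha_0\eb_1$, where
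\[
 \alpha_0=3/5 .
\]
The coupling in \eqref{eq:Sq} is then small, so we are far from the nilpotent classes of \cite{DW}.

\subsection{Class Decomposition}

Without walls, \eqref{eq:OS} preserves each \emph{class} $\omega=\sum_n\omega_ne^{i(n+\mu)Y}$. With $p=(\alpha,\kappa,\mu)$ it becomes
\begin{equation}\label{eq:class}
 \partial_s\omega_n=(L(p)\omega)_n-\nu k_n^2\omega_n,\qquad (L(p)\omega)_n=\frac\alpha2(\rho_{n+1}\omega_{n+1}-\rho_{n-1}\omega_{n-1}),
\end{equation}
where $k_n^2=\kappa^2+(n+\mu)^2$ and $\rho_n=1-k_n^{-2}$. For real $p$ the operator $L(p)$ on $\ell^2(\Z)$ is a compact perturbation of a bounded skew-adjoint one. Its spectrum off the imaginary axis therefore consists of isolated eigenvalues of finite multiplicity. Its flow conserves
\[
 Q(\omega)=\sum_n\rho_n|\omega_n|^2 .
\]
The negative terms of $Q$ correspond to the modes inside the unstable disc of \cite{Li}, which is the unstable ellipsoid of \cite{DW}. We write $p_0=(\alpha_0,\alpha_0,0)$.

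\section{Unstable Classes}

The energy of a perturbation limits its growth rate in the time $s$ to $1/2$. We need an eigenvalue larger than half of this, and we need it to be the largest among all $\mu$.

\subsection{The Most Unstable Class}

The continued fractions below go back to Meshalkin and Sinai \cite{MS}, and the lower bound is of the type in \cite{DMW,DW}.

\begin{lemma}\label{lem:spec}
The spectrum of $L(p_0)$ in $\re z>0$ is a single, algebraically simple eigenvalue $\sigma_0>0.255$. For every real $\mu$, all eigenvalues of $L(\alpha_0,\alpha_0,\mu)$ satisfy $\re z\leq\sigma_0$.
\end{lemma}

\begin{proof}
By periodicity in $\mu$ and the symmetry $Y\mapsto\pi-Y$ we may take $0\leq\mu\leq1/2$. With $z=\alpha_0l/2$ and $g_n=\rho_n\omega_n$, the eigenvalue equation is
\begin{equation}\label{eq:rec}
 l\omega_n=g_{n+1}-g_{n-1}.
\end{equation}

Suppose $\mu<1/5$. Then $\rho_0<0$ and all other $\rho_n$ are positive, so a subspace on which $Q$ vanishes has dimension at most one. Letting $s\to-\infty$ shows that $Q$ vanishes on the sum of the root spaces with $\re z>0$. Hence there is at most one such eigenvalue, and it is simple. It is real because $L$ is real.

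For $l>0$ the decaying solutions of \eqref{eq:rec} on each half-line form a space of dimension at most one, since the Wronskian has constant modulus. On $n\geq1$ such a solution is given by $g_n=-r_ng_{n-1}$, where $r_n=1/(l/\rho_n+r_{n+1})$ is a convergent positive continued fraction. It decays because $r_nr_{n+1}\leq1/(1+l^2)$. The other half-line is similar. Matching at $n=0$ shows that $l$ is an eigenvalue exactly when
\[
 l=F_\mu(l):=|\rho_0|\,\bigl(r(\mu)+r(-\mu)\bigr),\qquad r(\mu)=\cfrac{1}{l/\rho_1+\cfrac{1}{l/\rho_2+\cdots}} .
\]
At $\mu=0$ we have $|\rho_0|=16/9$, $\rho_1=9/34$ and $\rho_2=84/109$. Since $r\geq(l/\rho_1+\rho_2/l)^{-1}$, it follows that $F_0(l)>l$ whenever
\[
 l^2<\rho_1(2|\rho_0|-\rho_2)=1366/1853 .
\]
This includes $l=0.85$. Also $F_0(l)\to0$ as $l\to\infty$. So there is a unique root $l_0>0.85$, with $F_0(l)<l$ for $l>l_0$. We put $\sigma_0=0.3\,l_0$.

We claim that $F_\mu\leq F_0$, so that every root of $F_\mu(l)=l$ is at most $l_0$. Let $x_n=\rho_n/l$ for odd $n\geq1$ and $x_n=l/\rho_n$ for even $n\geq2$. With $x\parallel x'=xx'/(x+x')$,
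\[
 r=x_1\parallel\bigl(x_2+(x_3\parallel(x_4+\cdots))\bigr).
\]
Thus $r$ is increasing, concave and homogeneous of degree one in $(x_n)$; this is the concavity of resistance \cite{SH}. The function $1-(\alpha_0^2+t^2)^{-1}$ is concave for $t\geq4/5$. For $t\geq9/5$ its reciprocal $1+(t^2-16/25)^{-1}$ exceeds $1$ and has second derivative less than $2$. Hence $\frac12(x_n(\mu)+x_n(-\mu))\leq(1+\mu^2)x_n(0)$ for all $n\geq1$, and so
\[
 r(\mu)+r(-\mu)\leq2(1+\mu^2)r(0).
\]
The claim follows, because $(1+\mu^2)|\rho_0|=(1+\mu^2)(0.64-\mu^2)/(0.36+\mu^2)\leq16/9$.

Now suppose $1/5\leq\mu\leq1/2$. Then $\rho_0,\rho_{-1}\leq0$ and the other $\rho_n$ are positive. Multiplying \eqref{eq:rec} by $|\rho_n|\bar\omega_n$ and summing gives
\[
 \re l\,\sum_n|\rho_n||\omega_n|^2=2\re(\bar g_{-2}g_{-1}-\bar g_0g_1).
\]
If $l\neq0$ then $g\neq0$, so $(\re l)^2\leq\max(|\rho_0\rho_1|,|\rho_{-1}\rho_{-2}|)$. Both products are values of
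\[
 \Bigl(\frac1{\alpha_0^2+t^2}-1\Bigr)\Bigl(1-\frac1{\alpha_0^2+(1+t)^2}\Bigr),\qquad \frac15\leq t\leq\frac45 .
\]
The first factor decreases and the second increases. On the four intervals with endpoints $0.2$, $0.25$, $0.3$, $0.4$, $0.8$ this gives the upper bounds $0.72$, $0.71$, $0.70$, $0.67$. All are less than $0.85^2$.
\end{proof}

From now on we fix
\[
 \sigma=0.252,\qquad\gamma=0.501,\qquad\text{so that}\quad \tfrac12<\gamma<2\sigma .
\]

\subsection{Ancient Solutions in a Class}

To work on the whole time axis we sometimes replace $\nu$ by the nondecreasing function $\nu_T(s)=1/\max(-s,T)$, which equals $\nu$ for $s\leq-T$. We also write
\[
 q_z(Y)=\frac{i\alpha\sin Y}{z+i\alpha\sin Y}.
\]

\begin{lemma}\label{lem:bloch}
There is an absolute constant $C_1$ such that the following holds for every small $\mu_0>0$. Put $\sigma_-=\sigma_0-C_1\mu_0^2>0.255$ and
\[
 \mathcal D=\{p\in\mathbb C^3:\ |\alpha-\alpha_0|<\mu_0^2,\ |\kappa-\alpha_0|<\mu_0^2,\ |\mu|<2\mu_0\}.
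\]
There are functions $\phi^p(s,Y)$, $s\leq-1$, that are $2\pi$-periodic in $Y$ and holomorphic in $p\in\mathcal D$, such that $\OS(e^{i\mu Y}\phi^p)=0$. The function $\phi^p$ and each of its derivatives in $(s,Y)$ are $O(e^{\sigma_-s})$ uniformly in $p$. Moreover $\phi:=\phi^{p_0}$ is not identically zero.
\end{lemma}

\begin{proof}
The bounded operator $L(p)$ is holomorphic in $p$. Near $p_0$ its spectrum in $\re z\geq1/8$ is therefore one simple eigenvalue $z(p)$, with a holomorphic eigenvector $E(p)$. This eigenvector is smooth in $Y$, because the eigenvalue equation reads $\omega=q_zv$. By symmetry $z(p)$ is even in $\mu$, so $|z(p)-\sigma_0|\leq C_2\mu_0^2$ on $\mathcal D$ with $C_2$ absolute. Put $\lambda=\sigma_0-(C_2+1)\mu_0^2$. The resolvent of $L(p)$ is uniformly bounded for $\re z=\lambda$ and $p\in\mathcal D$.

We construct a right inverse of $\OS$ within the class, with viscosity $\nu_T$, in the norm $\|e^{-\lambda s}f\|_{L^2(\R;\ell^2)}$. Given $f$, solve $\mathcal B\omega_a=f$ forwards from $s=-\infty$. The energy estimate gives $\|\omega_a\|\leq C\|f\|$, since $\lambda>|\im\alpha|$ and $\re k_n^2\geq0$. The corresponding $v_a$ satisfies $\OS v_a=f-i\alpha\sin Y\,v_a$. Next solve $(\partial_s-L)\omega_b=i\alpha\sin Y\,v_a$ by the Laplace transform on $\re z=\lambda$. The transforms satisfy
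\begin{equation}\label{eq:gain}
 \hat\omega_b=q_z(\hat v_a+\hat v_b),
\end{equation}
so $\omega_b$ and its first two $Y$-derivatives are bounded by $C\|f\|$. Therefore
\begin{equation}\label{eq:bulk}
 \OS(v_a+v_b)=f-\nu_T(\partial_Y^2-\kappa^2)\omega_b
\end{equation}
differs from $f$ by at most $C\|f\|/T$. For large $T$ a Neumann series gives a right inverse. It is holomorphic in $p$ and bounded independently of $T$.

The function $\omega=e^{z(p)(s+T)}E(p)$ solves \eqref{eq:class} on $s<-T$ up to an error of norm $O(1/T)$ for the weight $e^{-\lambda(s+T)}$. Remove this error with the right inverse. For a large fixed $T$ the result is a nonzero solution, which we continue to $s=-1$. Parabolic smoothing on $[s-1,s]$ bounds all its derivatives pointwise at the cost of a power of $|s|$. Thus $C_1=C_2+2$ suffices.
\end{proof}

\begin{lemma}\label{lem:record}
We have $\phi(s,\pi-Y)=\phi(s,Y)$. Let $\omega_0(s)$ be the mean of $\omega=(\alpha_0^2-\partial_Y^2)\phi$. There are times $s_n\to-\infty$ and constants independent of $n$ such that
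\[
 \|\phi(s)\|_{H^j}\leq C_j|\omega_0(s_n)|e^{\sigma(s-s_n)}\quad(s\leq s_n),\qquad
 |\omega_0(s)|\geq c|\omega_0(s_n)|>0\quad(s_n-1\leq s\leq s_n).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:class}, $\partial_\tau Q+2Q=-2\sum\rho_n(k_n^2-1)|\omega_n|^2\leq0$. So any solution in the class $p_0$ that decays as $s\to-\infty$ has $Q\leq0$, and hence $\|\omega\|_{L^2}\leq C|\omega_0|$. Applied to $\phi(s,Y)-\phi(s,\pi-Y)$, which has mean zero, this gives the symmetry. Applied to $\phi$ it gives $|\partial_s\omega_0|\leq C|\omega_0|$. Thus $\omega_0$ never vanishes, and the last inequality holds for any choice of $s_n$.

Let $s_n$ maximise $e^{-\sigma s}|\omega_0(s)|$ on $(-\infty,-n]$. The maximum exists because $\sigma<\sigma_-$. Then $\|\omega(s)\|_{L^2}\leq C|\omega_0(s_n)|e^{\sigma(s-s_n)}$ for $s\leq s_n$. Differentiating \eqref{eq:OS} gives $\partial_s\|\partial_Y^j\omega\|_{L^2}\leq C_j\|\omega\|_{H^{j-1}}$ for $j\geq1$. Integrate from $-\infty$ and use induction on $j$.
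\end{proof}

\section{The Linearised Flow Between Walls}\label{sec:walls}

In this section $(\alpha,\kappa)$ is real and close to $(\alpha_0,\alpha_0)$. We construct two right inverses of $\OS$ with the no-slip condition. The first has a growth rate below $\sigma_0$ but is only available for $|s|\geq C_0N$. The second has a rate just above $\sigma_0$ and is available for $|s|$ larger than a constant. A wave packet can be kept exponentially small at the walls for a time of order $N$, which is enough to pass from one to the other.

\subsection{The Inviscid Problem}

Let $G_z(Y,Y')$ be the Dirichlet Green's function of the Rayleigh operator $\kappa^2-\partial_Y^2-q_z$ on $(0,\ell)$. This is a Hill operator, a point of view also taken in \cite{DM}.

\begin{lemma}\label{lem:green}
\begin{enumerate}
\item[(i)] There is an absolute constant $C$ such that for all $(\alpha,\kappa)$ near $(\alpha_0,\alpha_0)$ and all $N$, some $\lambda\in[0.253,0.254]$ satisfies $|G_z|\leq C$ on the line $\re z=\lambda$.
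\item[(ii)] For every $\lambda>\sigma_0$ outside a countable set, $|G_z(Y,Y')|\leq Ce^{-c|Y-Y'|}$ on $\re z=\lambda$, for all $N$ and all $(\alpha,\kappa)$ near $(\alpha_0,\alpha_0)$. Here $C$, $c>0$ and the neighbourhood depend on $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|\im z|\geq Z$ with $Z$ a large constant, $q_z$ is small. A Neumann series about $\kappa^2-\partial_Y^2$ then gives the exponential bound. So assume $|\im z|\leq Z$.

Let $M(z)\in SL_2(\mathbb C)$ be the monodromy matrix over $[0,2\pi]$, with $\tr M=2\cos\Theta$. Then
\[
 M^n=\frac{\sin n\Theta}{\sin\Theta}M-\frac{\sin(n-1)\Theta}{\sin\Theta}I .
\]
Suppose $|\sin\Theta|$ and $|M_{12}|$ are bounded below. The solutions with Cauchy data $(0,1)$ at the two walls grow at most like $e^{n|\im\Theta|}$ over $n$ periods. Their Wronskian is $\pm M_{12}\sin N\Theta/\sin\Theta$. Hence
\begin{equation}\label{eq:green}
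 |G_z(Y,Y')|\leq C\,\frac{e^{N|\im\Theta|}}{|\sin N\Theta|}\,e^{-|\im\Theta||Y-Y'|/2\pi}.
\end{equation}
The fraction is bounded if $N\Theta$ stays at a fixed distance from $\pi\Z$.

Take first $\alpha=\kappa=\alpha_0$. As $z\to\infty$ we have $M_{12}\to\kappa^{-1}\sinh2\pi\kappa$ and $\tr M\to2\cosh2\pi\kappa$, whereas $\tr M(\sigma_0)=2$. So the holomorphic functions $M_{12}$, $(\tr M)^2-4$ and $\partial_z\tr M$ have isolated zeros in $\re z>0$.

For (i), choose a closed interval $J\subset[0.253,0.254]$ of positive length such that $J+i[-Z,Z]$ contains none of these zeros. This persists for nearby $(\alpha,\kappa)$. The rectangle is covered by finitely many discs on which a branch of $\Theta$ is bounded and bi-Lipschitz, uniformly in the parameters. The set where $\operatorname{dist}(N\Theta,\pi\Z)<\epsilon$ is then covered by $O(N)$ sets of diameter $O(\epsilon/N)$. For a small fixed $\epsilon$ its projection to the real axis misses some $\lambda\in J$, and \eqref{eq:green} applies.

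For (ii), exclude the real parts of the zeros of $M_{12}$. If $\Theta$ is real there is a Bloch solution, so $z$ is an eigenvalue of a class with real $\mu$. By Lemma~\ref{lem:spec} this is impossible on $\re z=\lambda>\sigma_0$. By compactness $|\im\Theta|\geq c$ on the segment, also for nearby parameters, and \eqref{eq:green} applies again.
\end{proof}

\subsection{The No-Slip Condition}

For $f$ on $\R\times(0,\ell)$, let $|f|_j$ be the $L^2$ norm of $e^{-\lambda s}f$ on $\R\times(2\pi(j-1),2\pi j)$. Put
\[
 \|f\|_{(1)}=\sum_{j=1}^N|f|_j,\qquad\|f\|_{(\infty)}=\max_j|f|_j .
\]
Let $v\in L^2_{loc}(\R;H_0^1)$. We understand the equation $\OS v=f$, with \emph{slip} $m=(v_Y|_{Y=0},v_Y|_{Y=\ell})$, by moving all derivatives onto test functions that vanish to second order at the walls. This relation is preserved under $L^2_{loc}$ limits of $(v,f,m)$.

\begin{proposition}[Right Inverse]\label{prop:inverse}
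Let $\lambda$ be as in Lemma~\ref{lem:green}, and use the viscosity $\nu_T$. In case \textup{(i)} assume $T\geq C_0N$, with $C_0$ a large absolute constant. In case \textup{(ii)} assume $T\geq T_1(\lambda)$, with $T_1$ large and independent of $N$. Then for $\|f\|_{(1)}<\infty$ the equation $\OS v=f$ has a solution with zero slip and
\[
 \|v\|_{(\infty)}+\|v_Y\|_{(\infty)}\leq C\|f\|_{(1)} .
\]
\end{proposition}

\begin{proof}
We solve approximately for general data $(f,m)$, normed by $\|f\|_{(1)}+\|e^{-\lambda s}m\|_{L^2}$. Let $\Gamma$ be the Dirichlet inverse of $\kappa^2-\partial_Y^2$. Its kernel decays exponentially, so $\Gamma$, $\partial_Y\Gamma$ and $\partial_Y^2\Gamma$ are bounded in both norms, uniformly in $N$.

\emph{The interior.} Extend $f$ by zero, solve $\mathcal B\omega_a=f$ on $\R\times\R$ forwards from $s=-\infty$, and put $v_a=\Gamma\omega_a$ on $(0,\ell)$. For the part of $f$ in the $j$th cell, the energy estimate with weight $e^{-\lambda s+|Y-2\pi j|}$ is coercive when $\nu_T\leq\lambda/2$. Summing over $j$ gives $\|\omega_a\|_{(1)}\leq C\|f\|_{(1)}$.

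Define $v_b$ by $\hat v_b=G_z(q_z\hat v_a)$ on $\re z=\lambda$. Then \eqref{eq:gain} and \eqref{eq:bulk} hold. By Lemma~\ref{lem:green}, Plancherel's theorem and Minkowski's inequality, $\|v_b\|_{(\infty)}\leq C\|f\|_{(1)}$ in case (i), and $\|v_b\|_{(1)}\leq C\|f\|_{(1)}$ in case (ii). By \eqref{eq:gain} and $v_b=\Gamma\omega_b$, the same bounds hold for $v_b$ and $\omega_b$ with two $Y$-derivatives. The error in \eqref{eq:bulk}, measured in $\|\cdot\|_{(1)}$, is therefore at most
\[
 CNT^{-1}\|f\|_{(1)}\quad\text{in case (i)},\qquad CT^{-1}\|f\|_{(1)}\quad\text{in case (ii)}.
\]

\emph{The boundary layers.} Let $n(s)$ be the prescribed slip at $Y=0$ minus that of $v_a+v_b$. Its weighted $L^2$ norm $\|n\|$ is bounded by a constant times the norm of the data. The solution of $\partial_s\Lambda=\nu_T(\partial_Y^2-\kappa^2)\Lambda$ on $Y>0$ with boundary value $n$ is
\[
 \Lambda(s,Y)=\int_{-\infty}^se^{-\kappa^2r}\,\mathcal K(r,Y)\,n(s')\nu_T(s')\,ds',\qquad r=\int_{s'}^s\nu_T,\qquad \mathcal K=\frac{Ye^{-Y^2/4r}}{\sqrt{4\pi r^3}} .
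\]
We have $\|Y^j\partial_Y^j\mathcal K\|_{L^2_Y}=C_jr^{-3/4}$ and $r\geq\nu_T(s')(s-s')$. Young's inequality with the integrable kernel $e^{-\lambda s}s^{-3/4}$, $s>0$, gives
\begin{equation}\label{eq:layer}
 \sum_{j\leq2}\|e^{-\lambda s}Y^j\partial_Y^j\Lambda\|_{L^2(\R\times\R_+)}\leq CT^{-1/4}\|n\| .
\end{equation}

Let $\chi(Y)$ be a cutoff that equals $1$ near $0$ and vanishes for $Y\geq1$. Put $\omega_c=-\partial_Y(\chi\Lambda)$ and $v_c=\Gamma\omega_c$. Integration by parts shows that $v_c$ and $\partial_Yv_c-\chi\Lambda$ are integrals of $\chi\Lambda$ against bounded, exponentially decaying kernels. So the slip of $v_c$ is $(n,0)+O(T^{-1/4}\|n\|)$. Moreover
\[
 \OS v_c=i\alpha\sin Y\,(\omega_c-v_c)+\nu_T\,\partial_Y(2\chi'\Lambda_Y+\chi''\Lambda).
\]
Since $|\sin Y|\leq Y$, \eqref{eq:layer} bounds $v_c$, $\partial_Yv_c$ and $\OS v_c$ in $\|\cdot\|_{(1)}$ by $CT^{-1/4}\|n\|$. These computations are classical for smooth, compactly supported $n$ and extend by density. The wall $Y=\ell$ is treated in the same way.

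The sum of $v_a$, $v_b$ and the two layers has source and slip $(I+\mathcal E)(f,m)$, with $\mathcal E$ linear. Under the assumptions on $T$ we have $\|\mathcal E\|\leq1/2$. Apply the construction to $(I+\mathcal E)^{-1}(f,0)$.
\end{proof}

Where $f$ and the viscosity are smooth, a solution with zero slip is smooth. Indeed, after a cutoff in time it agrees with the energy solution, by duality. The usual parabolic estimates then bound any derivative of $v$ at a time $s\leq-1$ by
\begin{equation}\label{eq:smoothing}
 C(N|s|)^C\bigl(\|v\|_{L^2(s-1,s;H^1)}+\|f\|_{C^j([s-1,s]\times[0,\ell])}\bigr),
\end{equation}
where $C$ and $j$ depend only on the order of the derivative. The loss is polynomial because only powers of $\nu^{-1}$ and $\ell$ enter these estimates on a unit time interval.

\subsection{Wave Packets}

Define $\hat\Phi=\phi\,\eb_d+i\alpha_0^{-1}\phi_Y\,\eb_1$.

\begin{theorem}[Ancient Wave Packets]\label{thm:packet}
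For each $\delta\in(0,\pi)$ the number $\mu_0$ in Lemma~\ref{lem:bloch} can be chosen so that the following holds. Let $\eta\in C_c^\infty(\delta,2\pi-\delta)$ be complex valued, and let $\xi=\alpha_0\eb_1+O(1/N)$. For large $N$ there is a smooth no-slip solution $e^{i\xi\cdot X'}w$ of \eqref{eq:lin} on $s\leq-1$, $0\leq Y\leq\ell$, with
\[
 |w(s,Y)-\eta(Y/N)\hat\Phi(s,Y)|\leq CN^{-1}e^{\sigma s}.
\]
The constant $C$ does not depend on $N$.
\end{theorem}

\begin{proof}
Put $T=C_0N$ and $c=\delta\mu_0/4$. Choose $\mu_0$ so small that
\begin{equation}\label{eq:choice}
 c\leq C_0/1000,\qquad (C_1+1)C_0\,\mu_0^2\leq c/2 .
\end{equation}
Let $\lambda$ be given by Lemma~\ref{lem:green}(i), and fix $\lambda_+\in(\sigma_0,\sigma_0+\mu_0^2)$ as in Lemma~\ref{lem:green}(ii). In this proof $\lesssim$ allows a factor $C(N|s|)^C$, and applies to any fixed number of derivatives.

\emph{The packet without walls.} Let $y=Y/N$ and $\beta=\delta/\mu_0$, and let $\hat\eta$ be the Fourier transform of $\eta$ on $\R$. The function
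\[
 v^0=\frac1{2\pi}\int_{|\zeta|\leq N\mu_0}\hat\eta(\zeta)\,e^{-\beta\zeta^2/N}e^{i\zeta y}\,\phi^{(\alpha,\kappa,\zeta/N)}(s,Y)\,d\zeta
\]
solves $\OS v^0=0$. By Cauchy's estimates in $p$ and the rapid decay of $\hat\eta$,
\begin{equation}\label{eq:v0}
 |v^0-\eta(y)\phi|+|v^0_Y-\eta(y)\phi_Y|\leq CN^{-1}e^{\sigma_-s}.
\end{equation}
We may also write
\[
 v^0=\frac N{2\pi}\int\eta(y')\int_{-\mu_0}^{\mu_0}e^{-\beta N\mu^2+iN\mu(y-y')}\phi^{(\alpha,\kappa,\mu)}\,d\mu\,dy' .
\]
If $Y$ is within distance $2$ of a wall and $N$ is large, then $|y-y'|\geq\delta$ on the support of $\eta$. Move the inner contour to the other three sides of a rectangle of height $\mu_0/2$, on the side where $e^{iN\mu(y-y')}$ decays. The exponential is at most $e^{-cN}$ on the horizontal side and $e^{-3cN}$ on the vertical sides. So $|v^0|\lesssim e^{-cN+\sigma_-s}$ there.

Let $v^1$ be $v^0$ multiplied by two cutoffs. One vanishes within distance $1$ of the walls and equals $1$ beyond distance $2$. The other vanishes for $s\leq-2T-1$ and equals $1$ for $s\geq-2T$. Then $v^1$ satisfies the no-slip condition, and
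\[
 |\OS v^1|\lesssim e^{\sigma_-s}\bigl(e^{-cN}\mathbf 1_{s\geq-2T-1}+\mathbf 1_{-2T-1\leq s\leq-2T}\bigr).
\]

\emph{The remote past.} We have $\sigma_--\lambda\geq1/1000$, so $e^{-(\sigma_--\lambda)T}\leq e^{-cN}$ by \eqref{eq:choice}. Proposition~\ref{prop:inverse}(i) and \eqref{eq:smoothing} give a no-slip solution of $\OS v^2=-\OS v^1$ on $s<-T$ with
\[
 |v^2|\lesssim e^{-cN}e^{-\sigma_-T}e^{\lambda(s+T)}\leq e^{-cN}e^{\lambda s}.
\]
Let $\chi(s)$ equal $1$ for $s\leq-T-2$ and $0$ for $s\geq-T-1$. Then $f=\OS(v^1+\chi v^2)$ vanishes for $s\leq-T-2$. By the second condition in \eqref{eq:choice},
\[
 |f|\lesssim e^{-cN}e^{\sigma_-s}\mathbf 1_{s\geq-T-2}\lesssim e^{-cN/2}e^{\lambda_+s}.
\]

\emph{The recent past.} Proposition~\ref{prop:inverse}(ii) gives a no-slip solution of $\OS v^3=-f$ on $s<-T_1$. Continue it to $s=-1$ as the solution of an initial value problem. By the energy estimate this costs only a constant factor, so $|v^3|\lesssim e^{-cN/2}e^{\lambda_+s}$.

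Thus $v=v^1+\chi v^2+v^3$ is an exact no-slip solution of \eqref{eq:OS}. It satisfies \eqref{eq:v0} with $\sigma$ in place of $\sigma_-$. Here the polynomial factors are absorbed by $e^{-cN/2}$ and by $\lambda>\sigma$, and for $s\leq-2T$ we use $e^{\sigma_-s}\leq CN^{-1}e^{\sigma s}$.

Finally solve \eqref{eq:Sq} from $s=-\infty$ with zero boundary values. Its source is $O(N^{-1}e^{\sigma s})$, because $\eb_1-\alpha\kappa^{-2}\xi=O(1/N)$. The maximum principle for $|w^\perp|$ gives the same bound for $w^\perp$. Now \eqref{eq:split} defines $w$.
\end{proof}

\section{Nonlinear Ancient Solutions}

Fix $\delta$ and the corresponding $\phi$, and put $\Omega_\delta=\T^{d-1}\times(\delta,2\pi-\delta)$. We first follow an unmodulated wave through its nonlinear evolution. We then let its amplitude vary across the channel.

\subsection{The Planar Cell Problem}

Consider the two-dimensional Navier--Stokes equations with unit viscosity in the variables $(\tau,X_1,Y)$. The fields have mean zero and are $2\pi$-periodic in $\theta=\alpha_0X_1$ and in $Y$. We regard them as $\R^d$-valued and write $\av{\cdot}$ for the average over the fast variables. The flow $U=a\sin Y\,\eb_1$ is a solution, and $\Phi=\re(e^{i\theta}\hat\Phi)$ solves its linearisation.

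\begin{proposition}[Stress of the Instability]\label{prop:cell}
There are solutions $V_h$, $h\in\R$, defined for all $\tau\in\R$ and smooth in all variables, with $V_0=U$. For $\tau\leq0$,
\[
 V_h=U+h\Phi+W_h,\qquad W_h=O(e^{-2\sigma a}),
\]
and $V_h$ decays exponentially as $\tau\to\infty$. These bounds hold for all derivatives in $(h,\theta,Y)$, locally uniformly in $h$. The matrix
\[
 R(h)=\int_{\R}\av{V_h\otimes V_h-U\otimes U}\,d\tau
\]
is smooth in $h$ and diagonal. It satisfies $R(0)=0$, $R_{11}\leq0\leq R_{dd}$ and $\sup_hR_{dd}(h)=\infty$.
\end{proposition}

\begin{proof}
For $m\geq3$ use the norm $\|W\|_m^2=\sum_{i+j\leq m}\epsilon^{2j}\|\partial_\theta^i\partial_Y^jW\|_{L^2}^2$. In the energy estimate, transport by $U$ is skew, and stretching by $U$ contributes the rate $a/2$. Each commutator moves a $Y$-derivative onto $U$ and so gains a factor $\epsilon$. For small $\epsilon=\epsilon(m)$ we obtain
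\[
 \partial_\tau\|W\|_m\leq\gamma a\|W\|_m+C\bigl(\|W\|_m+\|h\Phi\|_{m+1}\bigr)^2 .
\]
Start with $W=0$ at a very negative time. Suppose that $\|h\Phi\|_{m+1}\leq Ae^{-\sigma(a-a_0)}$ for $a\geq a_0$, where $A/a_0$ is sufficiently small. As long as $\|W\|_m$ obeys the same bound,
\begin{equation}\label{eq:W}
 \|W\|_m\leq CA^2\int_a^\infty e^{\gamma(a'-a)-2\sigma(a'-a_0)}\frac{da'}{a'}\leq C\frac{A^2}{a_0}e^{-2\sigma(a-a_0)} .
\end{equation}
By continuity \eqref{eq:W} holds for all $a\geq a_0$.

For $h$ in a bounded set the hypothesis holds with $a_0$ large, and two-dimensional global regularity covers later times. The derivatives $\partial_h^jW$ satisfy linear inequalities with rate $\gamma a+Ce^{-\sigma a}$ and, by induction on $j$, with source $O(e^{-2\sigma a})$. They are therefore $O(e^{-2\sigma a})$ too. Let the starting time tend to $-\infty$ and take a diagonal subsequence to obtain $W_h$. Exponential decay as $\tau\to\infty$ is standard for unforced planar flow of mean zero, and follows for the $h$-derivatives from their linear equations.

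By Lemma~\ref{lem:record}, $U$ and $\Phi$ are invariant under the reflection $Y\mapsto\pi-Y$ combined with the shift $\theta\mapsto\theta+\pi$. So is $V_h$, and hence $R$ is diagonal.

Clearly $R_{dd}=\int\av{(V_h)_d^2}\,d\tau\geq0$. The function $E=\av{|V_h|^2-|U|^2}$ vanishes at $\tau=\pm\infty$ and satisfies $\partial_\tau E+2E=2\av{|V_h|^2-|\nabla V_h|^2}$. The only modes inside the unit disc are $(\pm\alpha_0,0)$, and they point along $\eb_d$. Therefore
\[
 R_{11}+R_{dd}=\int E\,d\tau=\int\av{|V_h|^2-|\nabla V_h|^2}\,d\tau\leq R_{dd}.
\]

Finally take $a_0=|s_n|$ from Lemma~\ref{lem:record}, and choose $h$ with $h|\omega_0(s_n)|=\epsilon_1a_0$, where $\epsilon_1$ is small and independent of $n$. Then \eqref{eq:W} holds with $m=3$ and $A=C\epsilon_1a_0$. For $a_0\leq a\leq a_0+1$, the coefficient of $e^{i\theta}$ in $(V_h)_d$ has modulus at least $(c\epsilon_1-C\epsilon_1^2)a_0$. Hence $R_{dd}(h)\geq c'a_0^2\log(1+1/a_0)$, which tends to infinity with $n$.
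\end{proof}

\subsection{Rapidly Decaying Oscillations}

Derivatives normal to the walls are not controlled uniformly in $N$, so we use tangential ones. As in nonlinear geometric optics \cite{JMR}, we treat the phase of the oscillation as an extra variable.

Fix $K\in\mathcal L$. A \emph{family} is a function of $(x,\vartheta)\in\Omega\times\R/2\pi\Z$. Put $Z_0=\partial_\vartheta$ and $Z_j=\partial_j-K_j\partial_\vartheta$ for $1\leq j<d$, and define
\[
 \|f\|^2=\sum_{|\beta|\leq d}\|Z^\beta f\|_{L^2}^2,\qquad[f]=\sum_{|\beta|\leq d}\sup|Z^\beta f| .
\]
The $Z_j$ commute with $\nabla$ and $P$ and are tangent to the walls. In the coordinates $(x',K\cdot x'+\vartheta)$ they are the partial derivatives on a $d$-dimensional torus. Sobolev embedding on this torus gives, for $f$ vanishing at the walls,
\begin{equation}\label{eq:sob}
 \|f|_{\vartheta=0}\|_{L^2(\Omega)}\leq C\|f\|,\qquad\sup|f|^2\leq C\|f\|\|\partial_yf\|,\qquad\|f\otimes f\|^2\leq C\|f\|^3\|\partial_yf\| .
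\end{equation}
The first inequality needs no boundary condition. No constant depends on $K$.

Let $u$ be a family of strong solutions whose data are smooth in $(x,\vartheta)$. By (F2) and translation invariance we may differentiate it along the $Z_j$. Let $\bar u=\bar U(t,y)\eb_1+\bar u'$ be a smooth divergence-free family that vanishes at the walls and satisfies
\[
 \partial_t\bar u+\dv(\bar u\otimes\bar u)-\Delta\bar u+\nabla\bar\pi=r_1+\dv r_2 .
\]
Then $\tilde u=u-\bar u$ obeys
\begin{equation}\label{eq:energy}
 \partial_t\|\tilde u\|^2+\|\nabla\tilde u\|^2\leq\bigl(\sup|\bar U_y|+C[\bar u']^2+C\|\tilde u\|^4\bigr)\|\tilde u\|^2+2\|r_1\|\|\tilde u\|+C\|r_2\|^2 .
\end{equation}
To see this, apply $Z^\beta$ and test with $Z^\beta\tilde u$. The shear $\bar U$ commutes with $Z^\beta$ and gives the first term. Integrate the other quadratic terms and $r_2$ by parts, and use \eqref{eq:sob} and Young's inequality.

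We call a sequence of such families $\bar u_N$ on $[0,1]$, with vectors $K=K_N$, \emph{transient} if $r_2=0$ and
\[
 [\bar u_N]\leq\frac{CN}{1+N^2t},\qquad\int_0^1\|r_1\|\,dt\leq C .
\]

\begin{lemma}\label{lem:limit}
Let $\bar u_N$ be transient.
\begin{enumerate}
\item[(i)] If smooth families of data in $H$ satisfy $\|u_N(0)-\bar u_N(0)\|\leq C$, then their solutions exist on an interval $[0,t_1]$, and $(u_N-\bar u_N)|_{\vartheta=0}$ is bounded in $\mathcal X$. The time $t_1$ and the bound depend only on the constants $C$.
\item[(ii)] Set $\vartheta=0$. Let $u_N$ be strong solutions on $[0,t_1]$ with attainable data, such that $u_N-\bar u_N$ is bounded in $\mathcal X$. If $w\in H$ and
\begin{equation}\label{eq:kick}
 (u_N(0),\psi)+\int_0^{t_1}(\bar u_N\otimes\bar u_N,\nabla\psi)\,dt\longrightarrow(w,\psi)\qquad\text{for all }\psi\in\mathcal V,
\end{equation}
then $w$ is attainable.
\end{enumerate}
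\end{lemma}

\begin{proof}
For (i) use \eqref{eq:energy} with $\bar U=0$. The function $E=1+\|\tilde u\|^2$ satisfies $\dot E\leq k(t)E+CE^3$ with $\int_0^1k\leq C$. So $E$ and $\int\|\nabla\tilde u\|^2$ are bounded on a fixed interval. Now use \eqref{eq:sob} and (F1).

For (ii), note that $\bar u_N\to0$ uniformly away from $t=0$. By (F1), a subsequence of $u_N$ converges in $C^\infty((0,t_1]\times\overline\Omega)$ to some $u$. This limit lies in $\mathcal X$, and $u(t)\in\overline\G$ for $t>0$. In the identity
\[
 (u_N(t),\psi)=(u_N(0),\psi)+\int_0^t(u_N,\Delta\psi)+(u_N\otimes u_N,\nabla\psi)\,dt'
\]
insert $u_N=\bar u_N+\tilde u_N$. The terms under the integral that are linear in $\bar u_N$ tend to zero, since $\int\sup|\bar u_N|\,dt\to0$. Those containing only $\tilde u_N$ converge by dominated convergence in time. By \eqref{eq:kick}, $u$ is a strong solution with initial value $w$.
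\end{proof}

Let $\mathcal R$ be the set of symmetric matrix fields $S\in C^\infty(\overline\Omega)$ for which $-P\dv S$ is attainable. Lemma~\ref{lem:limit} with $\bar u_N=0$ shows that $\mathcal R$ is closed in $C^\infty(\overline\Omega)$. Adding a field whose divergence is a gradient preserves $\mathcal R$.

\subsection{Modulated Instabilities}

\begin{proposition}\label{prop:first}
For every real $\eta\in C_c^\infty(\Omega_\delta)$ we have $R(\eta)\in\mathcal R$.
\end{proposition}

\begin{proof}
Since $\mathcal R$ is closed and $R$ is smooth, we may assume that $\eta=\sum_k\eta_k(y)e^{ik\cdot x'}$ is a finite sum. Choose $K_N=(N\alpha_0+O(1))\eb_1\in\mathcal L$. All functions of the cell variables are evaluated at
\[
 h=\eta(x),\qquad\tau=N^2t,\qquad\theta=K_N\cdot x'+\vartheta,\qquad Y=Ny .
\]
Errors are measured in $[\,\cdot\,]$ unless stated otherwise.

\emph{Negative times.} Apply Theorem~\ref{thm:packet} to each $\eta_k$ with $\xi=(K_N+k)/N$. Multiply by $Ne^{i\vartheta}$, sum, and take the real part. This gives an exact no-slip solution $\Phi_N$ of the linearisation about $U_N$, with
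\[
 \Phi_N=N\eta\Phi+O(e^{-\sigma a}).
\]
Let $\Psi_h$ be the stream function of $W_h$ with mean zero. Put $W_N=\nabla^\perp(\Psi_\eta)$, where $\nabla^\perp$ acts in the plane $(x_1,y)$ on the composed function. Then $W_N$ is divergence free, vanishes near the walls, and equals $NW_\eta+O(e^{-2\sigma a})$.

Take $\bar u=U_N+\bar u'$ with $\bar u'=\Phi_N+W_N$. Up to a gradient its residual is
\[
 (\partial_t-\Delta)W_N+\dv(U_N\otimes W_N+W_N\otimes U_N)+\dv(\bar u'\otimes\bar u').
\]
Put $r_2=\bar u'\otimes\bar u'-N^2(\eta\Phi+W_\eta)^{\otimes2}$, which is $O(Ne^{-2\sigma a})$. By the equation for $W_h$, the remaining terms of order $N^3$ are the fast gradient of a cell pressure. They form a true gradient up to terms of order $N^2$. Hence $r_1=O(N^2ae^{-2\sigma a})$. Since $\sup|\partial_yU_N|=N^2a$, \eqref{eq:energy} gives for $a\geq1$
\[
 \partial_\tau\|\tilde u\|^2\leq\bigl(1.001\,a+Ce^{-2\sigma a}+CN^{-2}\|\tilde u\|^4\bigr)\|\tilde u\|^2+Ce^{-2\gamma a}.
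\]
Start with $\tilde u=0$ at $t=-n$. Since $2\gamma>1.001$, integration as in \eqref{eq:W} and a continuity argument show, for large $N$, that
\begin{equation}\label{eq:past}
 \|\tilde u\|\leq Ce^{-\gamma a}\qquad(-n\leq t\leq0),
\end{equation}
uniformly in $n$ and $N$. Also \eqref{eq:energy} bounds $\int\|\nabla\tilde u\|^2dt$, so the solution exists up to $t=0$ by \eqref{eq:sob} and (F1).

\emph{Positive times.} For $t\geq0$ let $\bar u_N$ be $U_N$ plus $\nabla^\perp$ of the composed stream function of $V_\eta-U$. Then $\bar u_N=NV_\eta+O(e^{-c\tau})$, and the residual is $O(N^2e^{-c\tau})$ up to a gradient. So $\bar u_N$ is transient. At $t=0$ it differs from the previous $\bar u$ by $O(1)$, and Lemma~\ref{lem:limit}(i) applies uniformly in $n$ and $N$.

Set $\vartheta=0$ and let $n\to\infty$. By (F1) a subsequence converges to a smooth solution $u_N$ on $(-\infty,t_1]$ with the same bounds in $L^2(\Omega)$ and $\mathcal X$. In particular $u_N(t)\in\G$ for all $t\leq t_1$.

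\emph{The limit.} For $t\leq0$, \eqref{eq:past} gives $u_N=NV_\eta+O(e^{-\sigma a})$ in $L^2(\Omega)$. For $\psi\in\mathcal V$,
\[
 (u_N(0)-U_N(0),\psi)=\int_{-\infty}^0(u_N-U_N,\Delta\psi)+(u_N\otimes u_N-U_N\otimes U_N,\nabla\psi)\,dt .
\]
We have $(U_N(0),\psi)\to0$, $\dv(U_N\otimes U_N)=0$ and $dt=N^{-2}d\tau$. The left side of \eqref{eq:kick} is therefore
\[
 \int_{\R}(V_\eta\otimes V_\eta-U\otimes U,\nabla\psi)\,d\tau+o(1).
\]
By the Riemann--Lebesgue lemma and dominated convergence this tends to $(R(\eta),\nabla\psi)$. Lemma~\ref{lem:limit}(ii) completes the proof.
\end{proof}

\section{Density of Ancient Solutions}

So far the stress takes its values on the single curve $R(h)$. However, the envelope $\eta$ is arbitrary, so it may itself oscillate. The decay of these oscillations produces further stresses.

\subsection{Oscillating Stresses}

For $k\in(\mathcal L\times\R)\setminus\{0\}$, put $\hat k=k/|k|$ and let $\Pi_k$ be the orthogonal projection onto $k^\perp$. The directions $\hat k$ are dense in the sphere.

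\begin{lemma}\label{lem:osc}
Let $S(x,\theta)$ be smooth, symmetric, $2\pi$-periodic in $\theta$, and zero for $x$ near the walls. Suppose that $S(x,Nk\cdot x)\in\mathcal R$ for all $N$. With $B=\Pi_k(S-\av S)\hat k$, we then have
\[
 \av S+\tfrac12\av{B\otimes B}\in\mathcal R .
\]
\end{lemma}

\begin{proof}
Evaluate at $\theta=Nk\cdot x+\vartheta$, let $K_N$ be the horizontal part of $Nk$, and put $u_N(0)=-P\dv S$. Let $B^\tau=\exp(\tau|k|^2\partial_\theta^2)B$ with $\tau=N^2t$, and define
\[
 (\bar u_N)_i=-\sum_j\partial_j\bigl(B_i^\tau\hat k_j-B_j^\tau\hat k_i\bigr)=-N|k|\,\partial_\theta B_i^\tau+O(e^{-|k|^2\tau}).
\]
This field is divergence free. Its leading term solves the heat equation in $\theta$ and is orthogonal to $k$. Its residual is therefore $O(N^2e^{-|k|^2\tau})$, and $\bar u_N$ is transient. Also
\[
 \dv S=N|k|\,\partial_\theta B+\nabla(\hat k\cdot S\hat k)+O(1),
\]
so $\|u_N(0)-\bar u_N(0)\|\leq C$. Finally $(u_N(0),\psi)\to(\av S,\nabla\psi)$, and Fourier series in $\theta$ give
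\[
 \int_0^\infty|k|^2\av{\partial_\theta B^\tau\otimes\partial_\theta B^\tau}\,d\tau=\tfrac12\av{B\otimes B}.
\]
Now apply both parts of Lemma~\ref{lem:limit}.
\end{proof}

\begin{proposition}[All Interior Stresses]\label{prop:all}
Every symmetric $S\in C_c^\infty(\Omega)$ belongs to $\mathcal R$.
\end{proposition}

\begin{proof}
Choose $\delta$ so that $S$ is supported in $\Omega_\delta$.

\emph{A line of stresses.} Let $g\in C_c^\infty(\Omega_\delta)$ with $|g|\leq1/4$, and let $\chi\in C_c^\infty(\delta,2\pi-\delta)$ be such that $\chi(y)=1$ on the support of $g$. Let $I(\theta,g)$ be the indicator function of the arc $[0,\pi+2\pi g]$, smoothed in $\theta$ by a fixed narrow mollifier. Changing $g$ only moves one of its two transition layers. Hence $\eta(x,\theta)=h\chi(y)I(\theta,g(x))$ satisfies
\[
 \av{R(\eta)}=g(x)R(h)+S_0(y),\qquad S_0(y)=\av{R(h\chi(y)I(\theta,0))}.
\]
The matrix $S_0$ is diagonal, so its divergence is a gradient. By Proposition~\ref{prop:first} we may apply Lemma~\ref{lem:osc} to $R(\eta)$ with $k=\eb_d$. Here $B=0$ because $R$ is diagonal. Thus $gR(h)\in\mathcal R$.

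By Proposition~\ref{prop:cell} there are $h_n$ with $|R(h_n)|\to\infty$ and $R(h_n)/|R(h_n)|\to D$. We have $D\neq0$ and $D_{11}\leq0\leq D_{dd}$, so $D$ is not a multiple of the identity. Since $\mathcal R$ is closed, $gD\in\mathcal R$ for all $g\in C_c^\infty(\Omega_\delta)$, of any size.

\emph{Stresses of rank one.} Take wave vectors $k_1,k_2,\dots$ and put $b_i=\Pi_{k_i}D\hat k_i$. We claim that
\begin{equation}\label{eq:rankone}
 gD+\frac14\sum_{i\leq j}g_i^2\,b_i\otimes b_i\in\mathcal R\qquad\text{for all }g,g_i\in C_c^\infty(\Omega_\delta).
\end{equation}
The case $j=0$ has just been proved. To pass from $j$ to $j+1$, replace $g$ by $g+g_{j+1}\cos\theta$ and apply Lemma~\ref{lem:osc} with $k=k_{j+1}$. Then $B=g_{j+1}\cos\theta\;b_{j+1}$, which gives the new term.

The lines spanned by the vectors $\Pi_kD\hat k$ are dense among all lines. Indeed, let $b$ be a unit vector that is not an eigenvector of $D$; such vectors are dense. The compression of $D$ to $b^\perp$ has a unit eigenvector $e$ with $b\cdot De\neq0$, for otherwise $Db$ would be parallel to $b$. Then $\Pi_eDe=(b\cdot De)b$, and $e$ can be approximated by directions $\hat k$.

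We finish with the decomposition familiar from convex integration \cite{DS}. Choose the lines of the $b_i$ close to those of all vectors $\eb_j$ and $\eb_j\pm\eb_l$, $j<l$. Then the $b_i\otimes b_i$ span the symmetric matrices, and $\mathrm{Id}=\sum\beta_ib_i\otimes b_i$ with all $\beta_i>0$. Write $S=\sum c_i(x)b_i\otimes b_i$ with $c_i$ linear in $S$. Let $\chi\in C_c^\infty(\Omega_\delta)$ equal $1$ on the support of $S$. For a large constant $A$, take $g=0$ and $g_i=2\chi\sqrt{c_i+A\beta_i}$ in \eqref{eq:rankone}. This gives $S+A\chi^2\,\mathrm{Id}\in\mathcal R$, and so $S\in\mathcal R$.
\end{proof}

\subsection{The Density Theorem}

Interior stresses carry no net momentum. The walls supply the missing directions.

\begin{theorem}[Density of Ancient Solutions]\label{thm:main}
Let $d\geq2$. For the Navier--Stokes equations \eqref{eq:NS} in the no-slip channel, every $w\in\mathcal V$ is attainable. Consequently $\G$ is dense in $H$, and is dense in $H\cap H_0^1$ for the $H^1$ norm. In particular, for every $t_*>0$ the values $u(t_*)$ of smooth solutions on $[0,t_*]$ are dense in $H$.
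\end{theorem}

\begin{proof}
If $\int_\Omega w=0$, then $w=-\dv S$ for a symmetric $S\in C_c^\infty(\Omega)$ by Appendix~\ref{app:div}. So $w$ is attainable by Proposition~\ref{prop:all}.

In general $\int_\Omega w$ is horizontal. Choose a horizontal vector function $j\in C_c^\infty(0,1)$ such that $w+Nj(Ny)$ has integral zero. This condition does not depend on $N$. The fields $u_N(0)=w+Nj(Ny)$ lie in $\mathcal V$ and are attainable. Let $\bar u_N(t,y)$ solve the Dirichlet heat equation with data $Nj(Ny)$. It solves \eqref{eq:NS} exactly, and $\dv(\bar u_N\otimes\bar u_N)=0$. The Dirichlet heat kernel with source point $y'$ is at most $Cy'/t$, so
\[
 |\bar u_N|\leq C\min\bigl(N,1/(Nt)\bigr).
\]
Thus $\bar u_N$ is transient, with $K_N=0$. For $\psi\in\mathcal V$ and large $N$ we have $(u_N(0),\psi)=(w,\psi)$. By Lemma~\ref{lem:limit}, $w$ is attainable.

The strong solution with data $w\in\mathcal V$ therefore lies in $\overline\G$ for small $t>0$, and it tends to $w$ in $H^1$ as $t\to0$. Since $\mathcal V$ is dense in $H$ and in $H\cap H^1_0$, so is $\G$. The last statement follows by translating ancient solutions in time.
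\end{proof}

\section{Conclusion}

The Bardos--Tartar conjecture holds for unforced flow between flat no-slip walls, in every dimension and for all horizontal periods. It holds in the stronger form in which the approximating solutions have an infinite past. The class decomposition supplies an unstable mode whose growth rate is maximal among the classes of its streamwise wavenumber and exceeds half of the energy bound. Maximality allows its wave packets to be continued backwards between the walls. The lower bound allows the nonlinear error to be controlled by energy estimates, which are insensitive to boundary layers.

The proof needs an exact solution of arbitrarily high frequency that satisfies the no-slip condition. It therefore does not cover a general body force or a general bounded domain, and we leave these no-slip cases open. The disc and the circular pipe have such solutions, given by Bessel functions, and are natural next cases. There the local growth rate varies across the domain, so Section~\ref{sec:walls} would have to be changed.

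\appendix

\section{Symmetric Inverse of the Divergence}\label{app:div}

Let $w\in C_c^\infty(\Omega;\R^d)$ have integral zero. We construct a symmetric $S\in C_c^\infty(\Omega)$ with $\dv S=w$. For the horizontal mean $\bar w(y)$, take $S_{id}=S_{di}=\int_0^y\bar w_i$ and all other entries zero. It remains to treat $w$ with horizontal mean zero. Let $\Delta'$ be the horizontal Laplacian. For $i,j<d$ put
\[
 S_{dd}=0,\qquad S_{id}=S_{di}=\partial_i\Delta'^{-1}w_d,\qquad F_i=\Delta'^{-1}(w_i-\partial_yS_{id}),
\]
\[
 S_{ij}=\partial_iF_j+\partial_jF_i-\delta_{ij}\sum_{l<d}\partial_lF_l .
\]
Direct differentiation gives $\dv S=w$. These operations do not enlarge the support in $y$.

\end{document}
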